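\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Opext}{Opext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Vect}{Vec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The number of semisimple Hopf algebras]{The number of semisimple Hopf algebras of prime power dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are $p^{n^3/8+O(n^{8/3})}$ semisimple Hopf algebras of dimension $p^n$ over an algebraically closed field of characteristic zero. This is the Hopf algebra counterpart of the Higman--Sims theorem, where the constant is $2/27$. The constant $1/8$ is already attained by abelian extensions. The proof combines a sharp bound for the Kac cohomology of $p$-groups with a structure theorem on commutator subgroups. We also show that there are $p^{n^3/6+O(n^{8/3})}$ integral fusion categories of dimension $p^n$, and we enumerate the group-theoretical Hopf algebras of arbitrary dimension.
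\end{abstract}
\maketitle

\section{Introduction}

Over an algebraically closed field $k$ of characteristic zero, the number $h(m)$ of isomorphism classes of semisimple Hopf algebras of dimension $m$ is finite \cite{St}. Among prime powers, complete lists exist in dimensions $p$, $p^2$, $p^3$ and $16$, see \cite{Zhu,Ma96,Ma95,Ka}. For finite groups, where lists also stop at small orders, the size of the classification problem is given by the theorem of Higman \cite{Hi} and Sims \cite{Si}: there are $p^{\frac{2}{27}n^3+O(n^{8/3})}$ groups of order $p^n$, and central extensions of elementary abelian groups by elementary abelian groups suffice to reach this number.

The corresponding construction for Hopf algebras is that of the \emph{abelian extensions} $k^G\to H\to kF$ of Kac \cite{Kac}. For a fixed matched pair of groups they form a group $\Opext(kF,k^G)$, which Galindo and Morales \cite{GM} described by means of relative group cohomology and computed for several families. Not every semisimple Hopf algebra is an abelian extension. So one would like to know how many semisimple Hopf algebras there are, and how much of this number extension theory explains.

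In this paper, we answer both questions asymptotically in prime power dimension. We prove (Theorem \ref{main}) that
\begin{equation}\label{eq:main}
h(p^n)=p^{\frac18 n^3+O(n^{8/3})},
\end{equation}
with an implied constant independent of $p$, and that the same formula counts the abelian extensions of dimension $p^n$. We know of no earlier determination of the growth of $h(p^n)$. We also prove that there are $p^{\frac16n^3+O(n^{8/3})}$ integral fusion categories of dimension $p^n$ (Theorem \ref{fusion}). Thus groups, Hopf algebras and quasi-Hopf algebras have the three different constants $\frac2{27}<\frac18<\frac16$. In particular, as $n\to\infty$, almost no semisimple Hopf algebra of dimension $p^n$ comes from a group algebra by twisting and dualizing, and almost no integral fusion category of dimension $p^n$ has a fiber functor. Using a theorem of Pyber \cite{Py}, we extend \eqref{eq:main} to all dimensions (Theorem \ref{general}). This last result is only for group-theoretical Hopf algebras, a class that contains all abelian extensions.

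The lower bound in \eqref{eq:main} follows quickly from the Kac exact sequence, and the difficulty lies in the upper bound. By \cite{DGNO,Os}, a semisimple Hopf algebra of dimension $p^n$ comes from a group $\Sigma$ of order $p^n$, a class $\omega\in H^3(\Sigma,k^\times)$ and a factorization $\Sigma=FG$, which need not be exact. Counting groups and classes separately gives only the constant $\frac2{27}+\frac16$, so they have to be counted together. From Sims we take the idea of controlling a group through a subgroup with few generators and the same commutator subgroup. In \cite{Si} the number of generators may be proportional to $n$. We show that it drops to $O(n^{2/3})$ after passing to a subgroup of small index, and this also controls $\omega$. From \cite{GM} we take the use of relative cohomology together with Mackey's tensor product theorem. It leads to the sharp bound $|\Opext(kF,k^G)|\le p^{ab(a+b)/2}$ for every matched pair with $|F|=p^a$ and $|G|=p^b$.

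The paper is arranged as follows. Section \ref{S2} collects estimates in group cohomology and the facts we need about Hopf algebras. In Section \ref{S3} we bound the Kac cohomology of $p$-groups and prove the lower bound. Section \ref{S4} contains the theorem on commutator subgroups. In Section \ref{S5} we prove \eqref{eq:main}, and in Section \ref{S6} we treat fusion categories and arbitrary dimensions.

\section{Preliminaries}\label{S2}

All groups are finite, $p$ is a prime, and $\log$ means $\log_p$. Constants implied by $O(\cdot)$ are absolute. For a group $X$ we write $X'$ for its commutator subgroup, $d(X)$ for its least number of generators, $\widehat X=\Hom(X,k^\times)$ and $H^i(X)=H^i(X,k^\times)$. We put $[x,y]=xyx^{-1}y^{-1}$ and ${}^xy=xyx^{-1}$. A group of order at most $p^n$, if it is a $p$-group, has at most $p^{n^2}$ subgroups and at most $p^{d(X)n}$ automorphisms.

\subsection{Cohomology of $p$-groups}
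The following estimates are standard consequences of the Lyndon--Hochschild--Serre spectral sequence.

\begin{lemma}\label{coh}
Let $P$ be a group of order $p^m$, with $m\le n$, and let $s\ge1$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $d(P)\le s$, then $|H^2(P)|\le p^{sn}$ and $|H^3(P)|\le p^{O(sn^2)}$. There are at most $p^{O(sn^2)}$ such groups $P$.
\item We have $\log|H^3(P)|\le m+\binom m2+\binom m3$. The restriction map on $H^3$ to a subgroup of index at most $p^s$ has kernel of order at most $p^{O(sn^2)}$.
\item Let $N$ be normal in $P$. The inflation $H^3(P/N)\to H^3(P)$ has kernel of order at most $p^{2n^2}$. If $d(N)\le s$ and $N'=P'$, its cokernel has order at most $p^{O(sn^2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $C$ of order $p$, the groups $H^1(C)$ and $H^3(C)$ have order $p$, and $H^2(C)=0$. For any group $X$ and a finite cyclic trivial module $B$, the sequence $0\to B\to k^\times\to k^\times\to0$ gives
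\begin{equation}\label{eq:cyclic}
|H^2(X,B)|\le|H^1(X)|\,|H^2(X)|.
\end{equation}

(a) Take $C$ central of order $p$. The spectral sequence gives
\[|H^2(P)|\le p^s|H^2(P/C)|,\qquad |H^3(P)|\le p\,|H^2(P/C,\F_p)|\,|H^3(P/C)|.\]
The group $P$ is determined by $P/C$ and a class in $H^2(P/C,\F_p)$. All three claims follow by induction, using \eqref{eq:cyclic}.

(b) Let $P_0$ have index $p$. The cohomology of a cyclic group with finite coefficients is a subquotient of the coefficients. Hence $|H^2(P)|\le p^{m-1}|H^2(P_0)|$, which gives Green's bound $\log|H^2(P)|\le\binom m2$. Likewise the kernel of $H^3(P)\to H^3(P_0)$ has order at most
\[p\,|H^1(P_0)|\,|H^2(P_0)|\le p^{1+(m-1)+\binom{m-1}2}.\]
Iterate along a chain of subgroups with successive indices $p$.

(c) Put $Q=P/N$. The kernel has order at most $|H^1(Q,\widehat N)|\,|H^2(N)|$, and the cokernel has order at most $|H^2(Q,\widehat N)|\,|H^1(Q,H^2(N))|\,|H^3(N)|$. For every finite module $M$ we have $|H^1(Q,M)|\le|M|^n$. If $N'=P'$ and $d(N)\le s$, then $\widehat N$ is a product of at most $s$ cyclic trivial modules. Now use (a) and \eqref{eq:cyclic}.
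\end{proof}

By a \emph{pair} of order $m$ we mean a group $\Sigma$ of order $m$ together with a class $\omega\in H^3(\Sigma)$. Pairs are counted up to isomorphism. We use the same letter for a class and for a normalized cocycle representing it.

\begin{lemma}\label{extend}
A given pair is the restriction to a subgroup of index at most $p^s$ of at most $p^{O(sn^2)}$ pairs of order $p^n$.
\end{lemma}

\begin{proof}
A $p$-group containing a given group $P_0$ with index $p$ is determined by an automorphism and an element of $P_0$. Apply this at most $s$ times, and then use Lemma \ref{coh}(b).
\end{proof}

\subsection{Abelian extensions}
Let $\Sigma=FG$ be a product of two subgroups, and let $\Lambda$ be the kernel of the augmentation $\Z[\Sigma/F]\oplus\Z[\Sigma/G]\to\Z$. The third relative cohomology group is
\[H^3(\Sigma;F,G)=\Ext^2_{\Z\Sigma}(\Lambda,k^\times).\]
By Shapiro's lemma there is an exact sequence
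\begin{equation}\label{eq:Kac}
H^3(\Sigma;F,G)\longrightarrow H^3(\Sigma)\longrightarrow H^3(F)\oplus H^3(G).
\end{equation}
If $F\cap G=1$, then $(F,G)$ is a matched pair and $H^3(\Sigma;F,G)\cong\Opext(kF,k^G)$ by \cite[Section 3]{GM}; see also \cite{BSV}. In that case \eqref{eq:Kac} is part of the Kac exact sequence. Abelian extensions are semisimple Hopf algebras.

\subsection{Group-theoretical Hopf algebras}
We refer to \cite{EGNO} for fusion categories. Let $\Vect_\Sigma^\omega$ be the category of $\Sigma$-graded vector spaces with associator $\omega$, and denote its simple objects by $\delta_g$. A fusion category is \emph{group-theoretical} if it is Morita equivalent to some $\Vect^\omega_\Sigma$, and a Hopf algebra $H$ is so called if $\Rep H$ is. A $2$-cocycle $\psi$ on a group $L$ is \emph{nondegenerate} if the twisted group algebra $k_\psi L$ is simple.

\begin{definition}
A pair $(\Sigma,\omega)$ is \emph{admissible} if there are subgroups $F,G$ and $2$-cochains $\alpha$ on $F$ and $\beta$ on $G$ such that
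\[\Sigma=FG,\qquad \omega|_F=d\alpha,\qquad\omega|_G=d\beta,\]
and the cocycle $\psi=\alpha\beta^{-1}$ on $F\cap G$ is nondegenerate.
\end{definition}

We use the following two results.
\begin{enumerate}[label=\rm(\Roman*)]
\item Every integral fusion category of prime power Frobenius--Perron dimension is group-theoretical \cite{DGNO}. This applies to $\Rep H$ for $H$ semisimple of dimension $p^n$.
\item Every indecomposable module category over $\Vect_\Sigma^\omega$ is given by a subgroup $F$ and a cochain $\alpha$ with $d\alpha=\omega|_F$, taken modulo coboundaries. Every fiber functor on the corresponding dual category is given by a second such datum $(G,\beta)$, with $\Sigma=FG$ and $\alpha\beta^{-1}$ nondegenerate on $F\cap G$ \cite{Os}.
\end{enumerate}
Put $\kappa(\Sigma)=\sum_{F\le\Sigma}|H^2(F)|$. A Hopf algebra is determined by its category of representations and its fiber functor, so (II) has the following consequence.

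\begin{lemma}\label{param}
The Morita class of $\Vect_\Sigma^\omega$ contains at most $\kappa(\Sigma)$ fusion categories. It contains $\Rep H$ for at most $\kappa(\Sigma)^2$ Hopf algebras $H$, and for none unless $(\Sigma,\omega)$ is admissible. If $|\Sigma|=p^n$, then $\kappa(\Sigma)\le p^{2n^2}$. \qed
\end{lemma}

\begin{lemma}\label{nondeg}
Let $\psi$ be a nondegenerate $2$-cocycle on $L$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $J,D\le L$ satisfy $xz=zx$ and $\psi(x,z)=\psi(z,x)$ for all $x\in J$ and $z\in D$, then $|J|\le[L:D]$.
\item The restriction of $\psi$ to a Sylow subgroup $L_p$ is nondegenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $k_\psi L=\operatorname{End}(U)$, with standard basis $(e_g)_{g\in L}$. The regular module is a multiple of $U$, so $e_g$ has trace zero on $U$ for $g\neq1$. Therefore the fixed space of $D$, acting on $\operatorname{End}(U)$ by conjugation, has dimension $|L|/|D|$. It contains the $e_x$ with $x\in J$, which proves (a).

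A simple $k_\psi L_p$-module of dimension $e$ occurs in $U$ with multiplicity $e\sqrt{|L|}/|L_p|$. This is an integer, so $\sqrt{|L_p|}$ divides $e$, which proves (b).
\end{proof}

\section{Kac cohomology of $p$-groups}\label{S3}

In this section we bound the relative cohomology of a factorized $p$-group. The factorization is not assumed to be exact, since this generality is needed in Section \ref{S5}.

\begin{theorem}\label{Kacbound}
Let $P=FG$ be a $p$-group and $L=F\cap G$, with $|L|=p^l$, $|F|=p^{l+a}$ and $|G|=p^{l+b}$. Then
\[|H^3(P;F,G)|\le|H^2(L)|\;p^{\frac12ab(a+b)+abl}.\]
\end{theorem}

\begin{proof}
Let $I_F\subset\Z[P/F]$ and $I_G\subset\Z[P/G]$ be the augmentation kernels. Since $P=FG$, we have $P/F\times P/G\cong P/L$. The map $(x,y)\mapsto x-y$ gives an exact sequence
\[0\to I_F\otimes I_G\to\Z[P/L]\to\Lambda\to0.\]
Hence $|H^3(P;F,G)|\le|H^2(L)|\,|\Ext^1_{\Z P}(I_F\otimes I_G,k^\times)|$.

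Choose chains $F=F_0<\dots<F_b=P$ and $G=G_0<\dots<G_a=P$ with successive indices $p$. Write $I(C)$ for the augmentation ideal of a group $C$. Then $I_F$ has a filtration with quotients $\Ind_{F_i}^PI(F_i/F_{i-1})$, for $1\le i\le b$, and similarly for $I_G$. All these modules are $\Z$-free, and $F_iG_j=P$. By Mackey's tensor product theorem, $I_F\otimes I_G$ has a filtration whose quotients are the modules $\Ind_R^PX$, one for each $1\le i\le b$ and $1\le j\le a$, where
\[R=F_i\cap G_j,\qquad X=I(F_i/F_{i-1})\otimes I(G_j/G_{j-1}).\]

Put $R_0=F_{i-1}\cap G_{j-1}$. Then $|R|=p^{l+i+j}$ and $|R_0|=p^{l+i+j-2}$, so $R/R_0$ is the full product $F_i/F_{i-1}\times G_j/G_{j-1}$. By Shapiro's lemma and the inflation-restriction sequence,
\begin{align*}
|\Ext^1_{\Z P}(\Ind_R^PX,k^\times)|&=|H^1(R,\Hom(X,k^\times))|\\
&\le|H_1(R/R_0,X)|\;|\Hom_R(X,\widehat{R_0})|.
\end{align*}
For $C$ of order $p$ we have $H_0(C,I(C))=\Z/p$ and $H_1(C,I(C))=0$. By the K\"unneth formula, the first factor on the right equals $p$. The second is at most $|R_0|$, because $X$ is a cyclic $R$-module. Thus
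\[\log|\Ext^1_{\Z P}(I_F\otimes I_G,k^\times)|\le\sum_{i=1}^b\sum_{j=1}^a(l+i+j-1)=abl+\tfrac12ab(a+b).\qedhere\]
\end{proof}

\begin{corollary}\label{sharp}
For every matched pair with $|F|=p^a$ and $|G|=p^b$,
\[|\Opext(kF,k^G)|\le p^{\frac12ab(a+b)}.\]
Equality holds when $F$ and $G$ are elementary abelian and both actions are trivial.
\end{corollary}

\begin{proof}
The inequality is the case $L=1$ of Theorem \ref{Kacbound}. For trivial actions, \eqref{eq:Kac} gives
\begin{equation}\label{eq:lower}
|\Opext(kF,k^G)|\ge\frac{|H^3(F\times G)|}{|H^3(F)|\,|H^3(G)|}.
\end{equation}
By the K\"unneth formula, $\log|H^3(\F_p^m)|=m+\binom m2+\binom m3$. So for elementary abelian groups the logarithm of the right side is $ab+\binom a2b+a\binom b2=\frac12ab(a+b)$.
\end{proof}

\begin{proposition}\label{lower}
Let $m=\prod_pp^{n_p}>1$ and $\mu=\max_pn_p$. The abelian extensions of dimension $m$ give at least
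\[m^{-2\mu}\prod_pp^{\frac12n_p\lfloor n_p^2/4\rfloor}\]
pairwise non-isomorphic Hopf algebras.
\end{proposition}

\begin{proof}
Take $F=\prod_p\F_p^{\lfloor n_p/2\rfloor}$ and $G=\prod_p\F_p^{\lceil n_p/2\rceil}$, with trivial actions. Applying \eqref{eq:lower} one prime at a time, we see that $|\Opext(kF,k^G)|$ is at least the product in the statement.

An extension with a given middle term $H$ is determined by the Hopf algebra maps $k\widehat G=k^G\to H$ and $k\widehat F=(kF)^*\to H^*$. Each of $\widehat G$ and $\widehat F$ is generated by $\mu$ elements, and each of $H$ and $H^*$ has at most $m$ group-like elements. So $H$ occurs in at most $m^{2\mu}$ classes of extensions.
\end{proof}

\section{Commutator subgroups of $p$-groups}\label{S4}

Our goal here is to show that, after passing to a subgroup of small index, the commutator subgroup of a $p$-group is that of a subgroup with $O(n^{2/3})$ generators.

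\subsection{Spaces of alternating forms}
We say that a form \emph{vanishes on} a subspace $U$ if it is zero on $U\times U$. The first lemma is a variant, valid over every field, of Flanders' theorem on spaces of matrices of bounded rank \cite{Fl}.

\begin{lemma}\label{isotropic}
Let $W$ be a linear space of alternating forms on a finite-dimensional space $V$. There are $\zeta\in W$ and a subspace of codimension at most $2\rk\zeta$ on which every form in $W$ vanishes.
\end{lemma}

\begin{proof}
We use induction on $\dim V$, the case $W=0$ being clear. Take $0\ne\zeta_0\in W$, let $U$ be its radical, and write $V=T\oplus U$. By induction there are $\zeta_1\in W$ and a subspace $V_1\le U$ on which all forms in $W$ vanish, of codimension at most $2\rho$ in $U$, where $\rho=\rk(\zeta_1|_U)$.

Choose $U_1\le U$ of dimension $\rho$ on which $\zeta_1$ is nondegenerate. On $T\oplus U_1$, the matrices of $\zeta_1$ and $\zeta_1+\zeta_0$ differ only in the $T\times T$ block, and there they differ by an invertible matrix. So their Schur complements with respect to $U_1$ differ by an invertible matrix of size $\dim T$. One of the two forms therefore has rank at least $\rho+\frac12\dim T$. The codimension of $V_1$ in $V$ is at most $2\rho+\dim T$.
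\end{proof}

From now on we put $r=\lceil n^{1/3}\rceil+1$.

\begin{lemma}\label{sample}
Let $W$ be a linear space of alternating forms on a finite $\F_p$-space $V$, with $\dim W\le n$. There are subspaces $S$ and $V_1$ of $V$, with $\dim S=O(n^{2/3})$ and $\operatorname{codim}V_1\le4r$, such that every form in $W$ vanishing on $S$ vanishes on $V_1$.
\end{lemma}

\begin{proof}
Let $t=\lceil(n+r^2+2)/(r-1)\rceil$, so that $r\le t=O(n^{2/3})$. Let $S$ be spanned by independent uniformly random vectors $x_1,\dots,x_t,y_1,\dots,y_t$. Fix $\zeta\in W$ of rank at least $2r$.

If the $x_i$ span a space of dimension at most $r$ modulo the radical of $\zeta$, then some $r$ of them span the others. This has probability at most $2^tp^{-r(t-r)}$. If instead they span a larger space, the conditional probability that all $\zeta(x_i,y_j)$ are zero is at most $p^{-rt}$. Hence $\zeta$ vanishes on $S$ with probability at most $2p^{t+r^2-rt}<p^{-n}$.

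So we can choose $S$ such that all forms in $W$ vanishing on $S$ have rank less than $2r$. Apply Lemma \ref{isotropic} to the space of these forms.
\end{proof}

\subsection{Subgroups with few generators}
Let $\gamma_i(X)$ denote the terms of the lower central series. The next lemma is classical and is also used in the proof of Sims' theorem, see \cite{BNV}.

\begin{lemma}\label{Hall}
Let $X$ be a $p$-group and $K\le X$. If $K'\gamma_3(X)(X')^p=X'$, then $K'=X'$.
\end{lemma}

\begin{proof}
The abelian $p$-group $X'/K'\gamma_3(X)$ equals its $p$-th power, so it is trivial. Let $\mathfrak x=\bigoplus_i\gamma_i(X)/\gamma_{i+1}(X)$ be the graded Lie ring of $X$, and let $\mathfrak k$ be the subring generated by the image of $K$ in $\mathfrak x_1$. We have shown that $\mathfrak k_2=\mathfrak x_2$. If $\mathfrak k_i=\mathfrak x_i$, the Jacobi identity gives
\[\mathfrak x_{i+1}=[\mathfrak x_1,\mathfrak k_i]\subseteq[\mathfrak x_i,\mathfrak k_1]=\mathfrak k_{i+1}.\]
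Thus $\gamma_i(X)\le K'\gamma_{i+1}(X)$ for all $i\ge2$, and the claim follows.
\end{proof}

\begin{theorem}\label{structure}
There is an integer $s=O(n^{2/3})$, depending only on $n$, with the following property. For every group $\Sigma$ of order $p^n$ and all subgroups $F,G$, there are subgroups $N\le\Gamma\le\Sigma$, $F_0\le F\cap\Gamma$ and $G_0\le G\cap\Gamma$ such that
\begin{enumerate}[label=\rm(\roman*)]
\item the indices $[\Sigma:\Gamma]$, $[F:F_0]$ and $[G:G_0]$ are at most $p^s$;
\item $d(N)\le s$;
\item $N'=\Gamma'$, $(N\cap F_0)'=F_0'$ and $(N\cap G_0)'=G_0'$.
\end{enumerate}
In particular, $N$ is normal in $\Gamma$ and $\Gamma/N$ is abelian.
\end{theorem}

\begin{proof}
Among the triples $(\Gamma,F_0,G_0)$ with $F_0\le F\cap\Gamma$ and $G_0\le G\cap\Gamma$, choose one that minimizes
\[\log\bigl(|\Gamma'|\,|F_0'|\,|G_0'|\bigr)+r\log\bigl([\Sigma:\Gamma][F:F_0][G:G_0]\bigr).\]
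Comparison with $(\Sigma,F,G)$ shows that the three indices are at most $p^{3n/r}$.

Let $X$ be one of $\Gamma,F_0,G_0$. Minimality gives
\begin{equation}\label{eq:minimal}
\log[X':Y']\le3r\log[X:Y]\qquad\text{for all }Y\le X.
\end{equation}
Indeed, for $X=\Gamma$ we compare with $(Y,F_0\cap Y,G_0\cap Y)$, and in the other two cases we just replace $X$ by $Y$.

Let $V=X/X'X^p$ and $M=X'/\gamma_3(X)(X')^p$. The commutator induces an alternating bilinear map $V\times V\to M$. For $U\le V$, write $[U,U]$ for the span of its values on $U\times U$, so that $[V,V]=M$. Apply Lemma \ref{sample} to the space $M^*$ of forms on $V$. We obtain subspaces $S$ and $V_1$ with $[V_1,V_1]\subseteq[S,S]$.

Let $Y\le X$ be the preimage of $V_1$. The image of $Y'$ in $M$ is $[V_1,V_1]$. By \eqref{eq:minimal} it has codimension at most $12r^2$. After adding at most $24r^2$ vectors to $S$, we therefore have $[S,S]=M$, and still $\dim S=O(n^{2/3})$. Let $K_X$ be generated by lifts of a basis of $S$. By Lemma \ref{Hall}, $K_X'=X'$.

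The subgroup $N=\langle K_\Gamma,K_{F_0},K_{G_0}\rangle$ has the required properties.
\end{proof}

\section{The enumeration}\label{S5}

We now count the admissible pairs of order $p^n$. Since $sn^2=O(n^{8/3})$, any data that can be specified in $p^{O(sn^2)}$ ways may be regarded as fixed.

\subsection{Invariants of an admissible pair}
For each admissible pair $(\Sigma,\omega)$ of order $p^n$, choose $F,G,\alpha,\beta$ as in the definition, and then $\Gamma,N,F_0,G_0$ as in Theorem \ref{structure}. Put $L=F\cap G$. Let $\overline F$ and $\overline G$ be the images of $F_0$ and $G_0$ in the abelian group $Q=\Gamma/N$. Define $a,b,l,\nu$ by
\[|\overline F\cap\overline G|=p^l,\qquad|\overline F|=p^{l+a},\qquad|\overline G|=p^{l+b},\qquad|N|=p^\nu.\]
Then $a+b+l+\nu\le n$. Moreover $|F_0G_0|\ge|F_0||G_0|/|L|\ge p^{n-2s}$, so
\begin{equation}\label{eq:index}
[Q:\overline F\,\overline G]\le p^{2s}.
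\end{equation}

Let $\mathcal A$ be the group of isomorphism classes of tensor autoequivalences of $\Vect_N^\omega$. The natural map $\mathcal A\to\Aut(N)$ has kernel $H^2(N)$, see \cite[Section 2.6]{EGNO}. Hence $|\mathcal A|\le p^{2sn}$ by Lemma \ref{coh}(a). Conjugation by the invertible objects of $\Vect_\Gamma^\omega$ defines a homomorphism
\[\pi:\Gamma\to\mathcal A,\qquad\pi(g)=\delta_g\otimes-\otimes\delta_g^{-1},\]
which lifts the conjugation action of $\Gamma$ on $N$. Put $Z=N\cap\Ker\pi$.

An element $z\in N$ lies in $Z$ exactly when $\delta_z$ has a half-braiding in $\Vect_N^\omega$. This means that $z$ is central in $N$ and that the $2$-cocycle
\[\omega_z(x,y)=\frac{\omega(z,x,y)\,\omega(x,y,z)}{\omega(x,z,y)}\]
is a coboundary on $N$. Finally, define $u$ and $v$ by
\[Z_F=Z\cap F_0',\qquad Z_G=Z\cap G_0',\qquad|Z_F|=p^u,\qquad|Z_G|=p^v.\]
Clearly $u,v\le\nu$. We call $(a,b,l,\nu,u,v)$ the \emph{type} of the pair.

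The nondegeneracy of $\psi=\alpha\beta^{-1}$ enters only through the next lemma.

\begin{lemma}\label{uv}
We have $u+v\le l+\nu+2s$.
\end{lemma}

\begin{proof}
Put $J=Z_F\cap Z_G$ and $D=Z\cap L$. Both are subgroups of $L$ and are central in $N$. Let $z\in D$, and write $\omega_z=d\chi$ for a $1$-cochain $\chi$ on $N$. For $x\in N\cap F$ put $\alpha_z(x)=\alpha(x,z)/\alpha(z,x)$. Substituting $\omega=d\alpha$ in the definition of $\omega_z$ gives
\[\omega_z(x,y)=\frac{\alpha_z(x)\alpha_z(y)}{\alpha_z(xy)}\qquad(x,y\in N\cap F).\]
So $\alpha_z/\chi$ is a character of $N\cap F$. It is trivial on $(N\cap F)'$, which contains $F_0'$ by Theorem \ref{structure}(iii), and hence contains $J$. In the same way, $\beta_z/\chi$ is trivial on $J$. Therefore $\psi(x,z)=\psi(z,x)$ for all $x\in J$ and $z\in D$. Lemma \ref{nondeg}(a) gives $|J|\le[L:D]$.

Let $L_0=F_0\cap G_0$. Then
\[[L:D]\le[L:L_0]\,[L_0:L_0\cap N]\,[L_0\cap N:L_0\cap Z]\le p^{2s}\,p^l\,[N:Z].\]
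Thus $p^{u+v}=|Z_FZ_G|\,|J|\le|Z|\,|J|\le p^{2s+l+\nu}$.
\end{proof}

\subsection{Counting groups and cohomology classes}
Put
\begin{align*}
E&=ab\nu+\tfrac12(a+l)^2u+\bigl(\tfrac12b^2+bl\bigr)v,\\
\Omega&=\tfrac12ab(a+b)+abl.
\end{align*}

\begin{proposition}\label{groups}
The admissible pairs of a given type give rise to at most $p^{E+O(sn^2)}$ isomorphism classes of groups $\Gamma$.
\end{proposition}

\begin{proof}
By Lemma \ref{coh}(a) there are at most $p^{O(sn^2)}$ possibilities for the pair $(N,\omega|_N)$. Fix one, and identify $\Vect_N^\omega$ with a fixed model of this category. This fixes $\mathcal A$, the restriction $\pi|_N$, and $Z$. Fix also the subgroups $F_0'$ and $G_0'$ of $N$, in at most $p^{2n^2}$ ways.

Take a composition series of $Q$ passing through $\overline F\cap\overline G\le\overline F\le\overline F\,\overline G$. Choose $x_1,\dots,x_q\in\Gamma$ whose images generate its successive factors. Divide the indices into consecutive blocks $B_1,B_2,B_3,B_4$, the first three of sizes $l,a,b$. By \eqref{eq:index} we have $|B_4|\le2s$. We may choose
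\[x_i\in F_0\quad(i\in B_1\cup B_2),\qquad x_i\in G_0\quad(i\in B_3).\]
For $i\in B_1$, choose also $w_i\in N$ with $w_ix_i\in G_0$.

The group $\Gamma$ is determined by $N$, the automorphisms of $N$ induced by the $x_i$, the normal forms of the powers $x_i^p\in\langle N,x_1,\dots,x_{i-1}\rangle$, and the commutators $[x_i,x_j]\in N$ for $i<j$. We first record:
\begin{itemize}
\item the elements $\pi(x_i)\in\mathcal A$, which determine the automorphisms;
\item the normal forms of the $x_i^p$, and the elements $w_i$;
\item the commutators $[x_i,x_j]$ with $j\in B_4$.
\end{itemize}
There are at most $p^{O(sn^2)}$ possibilities for these data.

Since $\pi$ is a homomorphism, the recorded data determine the image under $\pi$ of every commutator $[x_i,x_j]$ and $[w_ix_i,x_j]$. So each of these commutators lies in a known coset of $Z$ in $N$. Such a coset meets $F_0'$ in at most $p^u$ elements and $G_0'$ in at most $p^v$ elements. Four cases remain.
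\begin{enumerate}
\item If $i,j\in B_1\cup B_2$, then $[x_i,x_j]\in F_0'$, and there are at most $p^u$ choices.
\item If $i,j\in B_3$, then $[x_i,x_j]\in G_0'$, and there are at most $p^v$ choices.
\item If $i\in B_1$ and $j\in B_3$, then
\[[w_ix_i,x_j]=w_i\,[x_i,x_j]\,({}^{x_j}w_i)^{-1}\]
lies in $G_0'$ and determines $[x_i,x_j]$. There are at most $p^v$ choices.
\item If $i\in B_2$ and $j\in B_3$, there are at most $p^\nu$ choices.
\end{enumerate}
These cases contain $\binom{a+l}2$, $\binom b2$, $bl$ and $ab$ pairs of indices, respectively. Together they give at most $p^E$ choices.
\end{proof}

\begin{proposition}\label{classes}
Let $\Gamma,N,F_0,G_0$ be as above. The group $\mathcal K$ of classes in $H^3(\Gamma)$ that are trivial on both $F_0$ and $G_0$ has order at most $p^{\Omega+O(sn^2)}$.
\end{proposition}

\begin{proof}
Let $\mathcal K_1\le H^3(Q)$ be the preimage of $\mathcal K$ under inflation. By Lemma \ref{coh}(c), $|\mathcal K|\le p^{O(sn^2)}|\mathcal K_1|$.

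The restriction to $\overline F$ of a class in $\mathcal K_1$ lies in the kernel of the inflation $H^3(\overline F)\to H^3(F_0)$, and likewise for $\overline G$. By Lemma \ref{coh}(c) again, $|\mathcal K_1|\le p^{4n^2}|\mathcal K_2|$, where $\mathcal K_2$ is the kernel of $H^3(Q)\to H^3(\overline F)\oplus H^3(\overline G)$.

Now restrict from $Q$ to its subgroup $\overline F\,\overline G$. By \eqref{eq:index}, Lemma \ref{coh}(b) and \eqref{eq:Kac},
\[|\mathcal K_2|\le p^{O(sn^2)}\,|H^3(\overline F\,\overline G;\overline F,\overline G)|.\]
Theorem \ref{Kacbound} finishes the proof.
\end{proof}

\begin{lemma}\label{optimum}
For every type that occurs, $E+\Omega\le\frac18n^3+O(sn^2)$.
\end{lemma}

\begin{proof}
Put $c=l+\nu$. Replacing $u$ by $\max(u-2s,0)$ changes $E$ by $O(sn^2)$. So by Lemma \ref{uv} we may assume that $u+v\le c$. Put $y=c-u\ge v$. Since $u,v\le\nu$, we have $l\le y$ and $l\le c-v$. We compare
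\[E+\Omega=\tfrac12ab(a+b)+abc+\tfrac12a^2u+\tfrac12b^2v+alu+blv+\tfrac12l^2u\]
term by term with the identity
\begin{multline*}
\tfrac12(a+y)(b+u)(a+b+c)=\tfrac12ab(a+b)+abc+\tfrac12a^2u+\tfrac12b^2y\\
+au\bigl(c-\tfrac u2\bigr)+by\bigl(c-\tfrac y2\bigr)+\tfrac12cyu.
\end{multline*}
We have $v\le y$, $l\le c-\frac u2$ and $l^2\le cy$. Also $lv\le v(c-\frac v2)\le y(c-\frac y2)$, because $t(c-\frac t2)$ is increasing on $[0,c]$. Hence
\[E+\Omega\le\tfrac12(a+y)(b+u)(a+b+c)\le\tfrac18(a+b+c)^3\le\tfrac18n^3,\]
where we used $(a+y)+(b+u)=a+b+c$.
\end{proof}

\begin{theorem}\label{main}
There are at most $p^{\frac18n^3+O(n^{8/3})}$ admissible pairs of order $p^n$. The number of isomorphism classes of semisimple Hopf algebras of dimension $p^n$ over $k$ is
\[h(p^n)=p^{\frac18n^3+O(n^{8/3})},\]
and the same formula holds for the number of those that are abelian extensions.
\end{theorem}

\begin{proof}
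There are at most $(n+1)^6$ types. For a given type, Proposition \ref{groups} leaves at most $p^{E+O(sn^2)}$ groups $\Gamma$. Each has at most $p^{3n^2}$ triples of subgroups $(N,F_0,G_0)$. For each triple that occurs with this type, Proposition \ref{classes} leaves at most $p^{\Omega+O(sn^2)}$ possibilities for $\omega|_\Gamma$. By Lemma \ref{extend}, each pair $(\Gamma,\omega|_\Gamma)$ comes from at most $p^{O(sn^2)}$ pairs $(\Sigma,\omega)$. Lemma \ref{optimum} now gives the first assertion.

The upper bound for $h(p^n)$ follows from (I) and Lemma \ref{param}. The lower bound, attained by abelian extensions, is Proposition \ref{lower}.
\end{proof}

\section{Applications}\label{S6}

\subsection{Fusion categories}
Integral fusion categories are the representation categories of semisimple quasi-Hopf algebras. To count them we drop the factorization from the argument above.

\begin{theorem}\label{fusion}
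The number of integral fusion categories of Frobenius--Perron dimension $p^n$ is $p^{\frac16n^3+O(n^{8/3})}$, whether they are counted up to tensor equivalence or up to Morita equivalence.
\end{theorem}

\begin{proof}
By (I) and Lemma \ref{param}, both numbers agree with the number of pairs of order $p^n$ up to a factor $p^{O(n^2)}$. The group $\F_p^n$ alone gives at least $p^{\binom n3-n^2}$ pairs.

For the upper bound, apply Theorem \ref{structure} with $F=G=1$, and write $|N|=p^\nu$ and $|\Gamma/N|=p^q$. As in Proposition \ref{groups}, the group $\Gamma$ is determined by $N$, by $q$ automorphisms of $N$, by $q$ power relations, and by $\binom q2$ commutators in $N$. So there are at most $p^{q^2\nu/2+O(sn^2)}$ groups $\Gamma$ for given $q$ and $\nu$. By Lemma \ref{coh}(b) and (c), $|H^3(\Gamma)|\le p^{q^3/6+O(sn^2)}$. Finally,
\[\tfrac16q^3+\tfrac12q^2\nu\le\tfrac16(q+\nu)^3\le\tfrac16n^3,\]
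and Lemma \ref{extend} completes the count.
\end{proof}

\begin{corollary}
\begin{enumerate}[label=\rm(\alph*)]
\item Among the semisimple Hopf algebras of dimension $p^n$, those obtained from group algebras by a sequence of twists and dualizations form a proportion $p^{-\frac{11}{216}n^3+O(n^{8/3})}$.
\item Among the integral fusion categories of dimension $p^n$, those with a fiber functor form a proportion $p^{-\frac1{24}n^3+O(n^{8/3})}$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) These Hopf algebras include the group algebras, and they all come from pairs with $\omega=1$. By Lemma \ref{param} and the Higman--Sims theorem, there are $p^{\frac2{27}n^3+O(n^{8/3})}$ of them. Now use Theorem \ref{main}.

(b) By Lemma \ref{param}, the number of these categories is $h(p^n)$ up to a factor $p^{O(n^2)}$. Now use Theorems \ref{main} and \ref{fusion}.
\end{proof}

\subsection{Arbitrary dimension}
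Let $m=\prod_pp^{n_p}>1$ and $\mu=\max_pn_p$. We need two results that depend on the classification of finite simple groups. First, at most $m^{O(\mu)}$ groups of order $m$ have Sylow subgroups of prescribed isomorphism types \cite{Py}. Second, a group whose Sylow subgroups are all generated by $\mu$ elements is generated by $\mu+1$ elements \cite{Gu,Lu}.

\begin{theorem}\label{general}
The number of isomorphism classes of group-theoretical Hopf algebras of dimension $m$ is
\[m^{O(\mu^{5/3})}\prod_pp^{\frac18n_p^3},\]
and the same formula holds for the number of those that are abelian extensions. Consequently, the number of group-theoretical Hopf algebras of dimension at most $x$ is $2^{(\frac18+o(1))(\log_2x)^3}$ as $x\to\infty$.
\end{theorem}

\begin{proof}
Abelian extensions are group-theoretical \cite{Na}, so Proposition \ref{lower} gives the lower bound.

Let $(\Sigma,\omega)$ be admissible of order $m$, with data $F,G,\alpha,\beta$ and $L=F\cap G$. Take a Sylow $p$-subgroup $P_1$ of $\Sigma$ containing one of $F$. Some conjugate ${}^{gf}P_1$, with $g\in G$ and $f\in F$, contains a Sylow $p$-subgroup of $G$. Then $P={}^fP_1$ contains Sylow $p$-subgroups $F_p$ of $F$ and $G_p$ of $G$. Since $|\Sigma|=|F||G|/|L|$, comparing orders shows that $P=F_pG_p$ and that $F_p\cap G_p$ is a Sylow subgroup of $L$. By Lemma \ref{nondeg}(b), the pair $(P,\omega|_P)$ is admissible.

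By Theorem \ref{main}, the number of possibilities for the isomorphism classes of these Sylow pairs is at most
\[\prod_pp^{\frac18n_p^3+O(n_p^{8/3})}=m^{O(\mu^{5/3})}\prod_pp^{\frac18n_p^3}.\]
Once they are fixed, there are at most $m^{O(\mu)}$ groups $\Sigma$. The class $\omega$ is determined by its restrictions to one Sylow subgroup $P$ for each prime, and each restriction lies in a prescribed orbit of $\Aut(P)$. This leaves at most $\prod_pp^{n_p^2}\le m^\mu$ classes.

Finally, $\Sigma$ has at most $m^{\mu+1}$ subgroups. Each subgroup $F$ satisfies $|H^2(F)|\le m^\mu$, by restriction to its Sylow subgroups. Thus $\kappa(\Sigma)\le m^{2\mu+1}$, and Lemma \ref{param} gives the upper bound.

For the last assertion, note that $\sum_pn_p^3\log_2p\le(\log_2m)^3$, with equality when $m$ is a power of $2$.
\end{proof}

\end{document}
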